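# Learning Halfspaces with Tsybakov Noise at the Optimal Rate in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time algorithm that learns a homogeneous halfspace in $\mathbb R^d$ under Tsybakov noise of any exponent $\alpha\in(0,1]$. It works for all well-behaved marginals, including all isotropic log-concave ones. It reaches disagreement $\epsilon$ with the target using $\tilde O(d\,\epsilon^{-(2-\alpha)/\alpha})$ examples, of which only $\tilde O(d\,\epsilon^{-(2-2\alpha)/\alpha})$ are labeled. Both bounds are optimal among all algorithms, up to logarithmic factors. For the weaker goal of excess error $\epsilon$, inefficient algorithms do better, and it was open whether efficient ones can match them. We show that efficient statistical query algorithms cannot: for them, our two exponents are exactly optimal.

## 1. The problem and the results

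Let $(x,y)\in\mathbb R^d\times\{\pm1\}$, with $d\ge2$, satisfy
$$\mathbb E[y\mid x]=s(x)\,h^*(x),\qquad h^*(x)=\operatorname{sign}(w^*\cdot x).$$
The unit vector $w^*$ and the function $s:\mathbb R^d\to[0,1]$ are unknown. Put $q=(1-\alpha)/\alpha$ and let $a\in(0,1]$. The *Tsybakov condition* [2] is
$$\Pr[s(x)<a\,p^{q}]\le p\quad\text{for all }p\in(0,1].\tag{T}$$
For $\alpha<1$ this is the usual condition $\Pr[s(x)/2\le t]\le At^{\alpha/(1-\alpha)}$, with $a=2A^{-q}$. For $\alpha=1$ it is Massart noise.

For $K\ge2$, call the marginal *$K$-regular* if, for every orthonormal pair $u,u'$:

- $(u\cdot x,u'\cdot x)$ has a density that is at most $K$ everywhere and at least $1/K$ on $[-1/K,1/K]^2$;
- $\Pr[|u\cdot x|\ge t]\le e^{1-t/K}$ for all $t>0$.

This is the "well-behaved" class of [7, 8], with its constants merged. Isotropic log-concave distributions are $K$-regular for an absolute constant $K$ [9].

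A learner draws $N$ independent examples with hidden labels and adaptively reveals $n$ of the labels. A passive learner reveals them all. There are two standard measures of error:
$$\operatorname{dis}(h)=\Pr[h\ne h^*],\qquad \operatorname{exc}(h)=\Pr[h\neq y]-\Pr[h^*\ne y]=\mathbb E[s\,\mathbf 1\{h\ne h^*\}].$$
Since $\operatorname{exc}\le\operatorname{dis}$, a bound on disagreement also bounds excess error.

### Previous results

The table lists the best polynomial-time bounds known to us, with $a$, $K$ and $\alpha$ fixed.

| Work | Range | Bound |
|---|---|---|
| Diakonikolas, Kane, Kontonis, Tzamos, Zarifis [6] | all $\alpha$ | $(d/\epsilon)^{O(1/\alpha)}$ examples; $\operatorname{poly}(d)\,\epsilon^{-O(1/\alpha^2)}$ if log-concave |
| Zhang and Li [7] | $\alpha>1/2$ | $\tilde O(d\,\epsilon^{-(2-2\alpha)/(2\alpha-1)})$ labels |
| Li and Zhang [8] | $\alpha>1/3$ | $\tilde O(d\,\epsilon^{-(8-6\alpha)/(3\alpha-1)})$ labels |
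| **This paper** | all $\alpha$ | $\tilde O(d\,\epsilon^{-(2-2\alpha)/\alpha})$ labels and $\tilde O(d\,\epsilon^{-(2-\alpha)/\alpha})$ examples |

Our label exponent is strictly smaller than those of [7, 8] for every $\alpha<1$ in their ranges. At $\alpha=1/2$, the bound drops from $d\epsilon^{-10}$ to $d\epsilon^{-2}$. Zhang and Li reached our label exponent only under a stronger, pointwise assumption, namely $s(x)\gtrsim\min(1,|w^*\cdot x|^q)$.

If running time is ignored, excess error $\epsilon$ is attainable with $O(d\epsilon^{-(2-\alpha)})$ examples [3, 4]. Under log-concave marginals it is attainable with $\tilde O(d\epsilon^{-(2-2\alpha)})$ labels [5]. The gap between efficient and inefficient learners is raised in [7] and left open in [8].

### New results

The upper bound uses the noise condition at only one scale.

**Theorem 1.** For each $K$ there is a constant $C_K$ with the following property. Let $\epsilon,\delta\in(0,\frac12]$, $\sigma\in(0,1]$ and $\Lambda\ge C_K\log\frac d{\epsilon\delta\sigma}$. Suppose the marginal is $K$-regular and
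$$\Pr[s(x)<\sigma]\le\epsilon\Lambda^{-15}.$$
Given these parameters, the algorithm of Section 3 outputs a halfspace $h$ with $\operatorname{dis}(h)\le\epsilon$, with probability at least $1-\delta$. It uses
$$n\le \frac{d\Lambda^{41}}{\sigma^2}\ \text{ labels},\qquad N\le\frac{d\Lambda^{55}}{\epsilon\sigma^2}\ \text{ examples},$$
and $\operatorname{poly}(d,N)$ time.

Under (T), take $\Lambda=C_{K,q}\log\frac d{a\epsilon\delta}$ with a large enough constant, and $\sigma=a(\epsilon\Lambda^{-15})^q$. This gives
$$n=\tilde O(d\,a^{-2}\epsilon^{-2q}),\qquad N=\tilde O(d\,a^{-2}\epsilon^{-1-2q}),$$
which are the bounds in the table. The hidden factor is $\Lambda^{O(1/\alpha)}$. We have chosen the powers of $\Lambda$ for easy checking and have not optimized them.

A standard Fano argument shows that both bounds are optimal up to logarithms. For the label bound, this covers all learners that draw polynomially many examples.

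**Theorem 2.** There are absolute constants $c_0,d_0>0$ with the following property. Let $d\ge d_0$ and $\epsilon\le1/9$. Suppose a learner attains $\operatorname{dis}\le\epsilon$ with probability at least $2/3$ on every instance of (T) with standard Gaussian marginal. Then, with $\bar\epsilon=9\epsilon\sqrt{2\log(24N)}$,
$$n\ge c_0\,d\,a^{-2}\,\bar\epsilon^{-2q},\qquad N\ge c_0\,d\,a^{-2}\,\bar\epsilon^{-1-2q}.$$

For excess error we use statistical queries (SQ). When the marginal is known, only expectations of the form $\mathbb E[yf(x)]$ carry information. Given $f:\mathbb R^d\to[-1,1]$, the oracle $\mathrm{SQ}(n,N)$ returns $\mathbb E[yf(x)]$ up to an adversarial error of at most
$$\operatorname{tol}(f)=\max\Big\{\frac{\|f\|_1}{\sqrt n},\ \sqrt{\frac{\|f\|_1}{N}}\Big\},\qquad \|f\|_1=\mathbb E|f(x)|.$$
This is the accuracy obtained by drawing $N$ examples, keeping each with probability $|f(x)|$, and labeling at most $n$ of those kept.

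The oracle covers the active SQ model of Balcan and Feldman [10]. One of their queries, with tolerance $\tau_1$ and filter tolerance $\tau_0$, can be answered by one call to $\mathrm{SQ}(\tau_1^{-2},\tau_1^{-2}\tau_0^{-1})$. The case $n=N$ models passive learning.

**Theorem 3.** Fix $q\ge0$, $\tau\ge1$ and $\iota\in(0,1)$. There are $d_0,\epsilon_0>0$ such that the following holds for $d\ge d_0$, $d^{-\tau}\le\epsilon\le\epsilon_0$, $a\le\frac12$ and $1\le n\le N\le d^\tau$. Suppose that
$$n\le d^{1-\iota}a^{-2}\epsilon^{-2q}\qquad\text{or}\qquad N\le d^{1-\iota}a^{-2}\epsilon^{-1-2q}.$$
Take any randomized algorithm that makes at most $d^\tau$ calls to $\mathrm{SQ}(n,N)$. There are a Gaussian instance of (T) and valid oracle answers for which its output, which may be any classifier, has $\operatorname{exc}>\epsilon$ with probability at least $2/3$.

**Corollary 4.** Fix $\alpha$ and $a\le\frac12$. Consider SQ learners for excess error under Gaussian marginals whose number of calls, $n$ and $N$ are all $\operatorname{poly}(d/\epsilon)$. Allowing factors polynomial in $d$ and $\log(1/\epsilon)$, the optimal exponent of $1/\epsilon$ is exactly $(2-2\alpha)/\alpha$ for $n$ and $(2-\alpha)/\alpha$ for $N$.

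So for every $\alpha<1$, the rates of the inefficient learners are unattainable in this model. Theorem 3 and Corollary 4 concern the SQ model only, whereas Theorem 2 applies to all algorithms.

## 2. The idea

Saha, Koren and Mansour [1] minimize a convex function from comparison bits whose bias has the correct sign but unknown strength. They multiply each bit by a direction chosen so that, whatever the strength, the product correlates with the direction to the optimum. A bounded potential then forces some iterate to be good, and restarts shrink the radius. We follow this scheme, with $s(x)$ in the role of the unknown strength.

For halfspaces the obvious product is $yx$. Its progress at an iterate $w$ is $y\,w^*\cdot x-y\,w\cdot x$. The first term has nonnegative mean, but the second is uncontrolled. Earlier work [7, 11] samples from a very thin band around $w^\perp$, where the second term is small. Tsybakov noise can nearly erase the signal in so thin a band.

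We cancel the second term exactly. Let the learner hold a *distribution* over $w$, and give each $w$ the reward
$$y\,(w\cdot x)\,(1-\lambda\,w\cdot x),\qquad \lambda=\frac{\mathbb E_w[w\cdot x]}{\mathbb E_w[(w\cdot x)^2]}.$$
The learner's average reward is zero for either label. The target's expected reward is $s(x)|w^*\cdot x|(1-\lambda w^*\cdot x)$, which is nonnegative when $\lambda$ is small.

If the distribution is spread out, $\lambda$ is small on a sizable part of a band almost as wide as the current error. If the distribution has collapsed, we instead reward distance from the point of collapse, which helps the target unless it is already there. All these rewards are quadratic in $w$, so matrix multiplicative weights [12] handles them efficiently.

Nonnegative reweighting of examples, and the usefulness of degree-two statistics in a band, appear in [6]. Band sampling comes from [5]. The collapse step resembles the capping of heavy clusters in the general-purpose active learner of Price and Zhou [13].

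## 3. The algorithm

Write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $\langle G,P\rangle=\operatorname{tr}(GP)$. Put $\zeta=e^{1-\Lambda/K}$. Choose $C_K$ large enough that
$$\Lambda\ge1000K^3,\qquad \zeta\le\Big(\frac{\epsilon\delta\sigma}{d\Lambda}\Big)^{100}.\tag{1}$$
For every unit vector $u$ and every $b\in[\zeta,1/K]$, regularity gives
$$\Pr[|u\cdot x|>\Lambda]\le\zeta,\qquad b/\Lambda\le\Pr[|u\cdot x|\le b]\le5K\Lambda b.\tag{2}$$
Indeed, the band has probability at least $4b/K^2$. Truncating a second coordinate at $\Lambda$ shows that it has probability at most $4K\Lambda b+\zeta$.

Set
$$\gamma=\sigma\Lambda^{-17},\qquad V=d\Lambda^3,\qquad \eta=\frac{\gamma}{16V},\qquad T=\Big\lceil\frac{d\Lambda^5}{\gamma^2}\Big\rceil .$$

**Main loop.** Start with $c=0$ and $r=1$. While $r>\epsilon\Lambda^{-3}$, replace $c$ by the output of $\mathrm{Phase}(c,r)$ and halve $r$. Return the halfspace $\operatorname{sign}(c\cdot x)$.

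**Phase$(c,r)$.** Let $b=r\Lambda^{-9}$. Matrices are indexed by $0,1,\dots,d$, and $e_0$ is the basis vector with index $0$. In round $t=1,\dots,T$, form
$$P=P_t=\frac{\exp(\eta\sum_{i<t}G_i)}{\operatorname{tr}\exp(\eta\sum_{i<t}G_i)}.$$
Define $\bar z\in\mathbb R^d$ and $\Sigma\succeq0$ by
$$P=P_{00}\begin{pmatrix}1&\bar z^\top\\ \bar z&\bar z\bar z^\top+\Sigma\end{pmatrix}.$$
Let $\mu=c+r\bar z$ and $u=\mu/|\mu|$, taking any unit vector $u$ if $\mu=0$. Let $\Pi=I-uu^\top$. Choose $G_t$ by the first rule that applies.

1. *Boundary round.* If $P_{00}<\frac14$, set $G_t=\operatorname{diag}(1,-1,\dots,-1)$.

2. *Collapse round.* If $\operatorname{tr}(\Pi\Sigma)<\Lambda^{-4}$, record $u_t=u$. Set $G_t=Q^\top\Pi Q$, where $Q=(-\bar z\ \ I_d)$.

3. *Query round.* Draw examples until one falls in the band $B=\{x:|u\cdot x|\le b\}$. For this $x$, put
$$m=\mu\cdot x/r,\qquad m_2=m^2+x^\top\Sigma x.$$
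*Accept* $x$ if $|x|^2\le d\Lambda^2$ and $\Lambda^{-7}\le m_2\le4\Lambda^2$. If $x$ is not accepted, set $G_t=0$. Otherwise reveal $y$ and set
$$\lambda=\frac m{m_2},\qquad g=\Big(\frac{c\cdot x}r,\ x\Big),\qquad \tilde g=e_0-\lambda g,\qquad G_t=\frac y2\big(g\tilde g^\top+\tilde gg^\top\big).$$

After round $T$, let $\hat u$ be a top unit eigenvector of $\sum u_tu_t^\top$, summed over the recorded vectors. Using $T$ fresh labeled examples, compute the average of
$$y\operatorname{sign}(\hat u\cdot x)\,\mathbf 1\{|\hat u\cdot x|>1/(2K)\}.\tag{3}$$
Output $\hat u$ if the average is positive, and $-\hat u$ otherwise.

## 4. Proof of Theorem 1

Fix a phase with $|c|\le1$, $\epsilon\Lambda^{-3}<r\le1$ and $|w^*-c|\le r$. Let $z^*=(w^*-c)/r$ and $\xi=(1,z^*)$, so that $1\le|\xi|^2\le2$. Define the target's *advantage* in round $t$ by
$$A_t=\xi^\top G_t\xi-|\xi|^2\langle G_t,P_t\rangle.$$
Since $\operatorname{tr}P=1$, every non-boundary round has
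$$|\bar z|^2+\operatorname{tr}\Sigma\le3,\qquad|\mu|\le3,\qquad|z^*-\bar z|\le3.\tag{4}$$
In a query round, write $m^*=w^*\cdot x/r=m+(z^*-\bar z)\cdot x$.

**Lemma 5.** Every round has $\|G_t\|\le6d\Lambda$ and $\langle G_t^2,P_t\rangle\le13d\Lambda^2$. Moreover:

- (a) In a boundary round, $A_t\ge\frac12$.
- (b) In a collapse round, $A_t\ge r^{-2}\sin^2\angle(u_t,w^*)-2\Lambda^{-4}$.
- (c) If $x$ is accepted in a query round, then $|\lambda|\le1/(8\Lambda)$ and $A_t=y\,m^*(1-\lambda m^*)$.

*Proof.* In a boundary round, $\|G_t\|=1$. Also $\xi^\top G_t\xi=1-|z^*|^2\ge0$ and $\langle G_t,P\rangle=2P_{00}-1<-\frac12$.

In a collapse round, $\|G_t\|\le1+|\bar z|^2\le4$, so $\langle G_t^2,P\rangle\le16$. Since $QPQ^\top=P_{00}\Sigma$, we have $\langle G_t,P\rangle<\Lambda^{-4}$. Since $Q\xi=(w^*-\mu)/r$ and $\Pi\mu=0$, we have $\xi^\top G_t\xi=|\Pi w^*|^2/r^2$. This gives (b).

Now let $x$ be accepted. On $B$ we have $|m|\le3\Lambda^{-9}$, so $|\lambda|\le3\Lambda^{-2}\le1/(8\Lambda)$. Writing $g=(m-\bar z\cdot x,\ x)$ and using the block form of $P$ gives
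$$e_0^\top Pg=P_{00}\,m,\qquad g^\top Pg=P_{00}\,m_2.$$
Hence
$$\langle G_t,P\rangle=y\,g^\top P\tilde g=yP_{00}(m-\lambda m_2)=0.$$
Also $g\cdot\xi=m^*$ and $\tilde g\cdot\xi=1-\lambda m^*$, which gives (c).

For the norms, $|g|\le1+(\sqrt3+1)|x|\le3\sqrt d\,\Lambda$ and $|\tilde g|\le1+|\lambda||g|\le2\sqrt d$. Thus $\|G_t\|\le6d\Lambda$. Finally, $\tilde g^\top P\tilde g=P_{00}(1-m^2/m_2)\le1$ and $g^\top Pg\le4\Lambda^2$, so
$$\langle G_t^2,P\rangle\le\tfrac12\big(|g|^2\,\tilde g^\top P\tilde g+|\tilde g|^2\,g^\top Pg\big)\le13d\Lambda^2.\qquad\square$$

**Lemma 6.** On every run, $\sum_{t\le T}A_t\le\gamma T/4$.

*Proof.* This is the standard potential argument [12]. Let $W_t=\operatorname{tr}\exp(\eta\sum_{i<t}G_i)$. By Lemma 5, $\eta\|G_t\|\le1$, so $e^{\eta G_t}\preceq I+\eta G_t+\eta^2G_t^2$. The Golden–Thompson inequality $\operatorname{tr}e^{X+Y}\le\operatorname{tr}(e^Xe^Y)$ gives
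$$\log W_{t+1}\le\log W_t+\eta\langle G_t,P_t\rangle+\eta^2V.$$
Also $\log W_1=\log(d+1)\le\Lambda$, and $\log W_{T+1}\ge\eta\sum_t\xi^\top G_t\xi/|\xi|^2$. Therefore
$$\sum_tA_t\le2\eta VT+\frac{2\Lambda}\eta=\frac{\gamma T}8+\frac{32d\Lambda^4}{\gamma}\le\frac{\gamma T}4.\qquad\square$$

**Lemma 7.** In a query round, let $Z_t=A_t\mathbf 1\{|m^*|\le4\Lambda\}$. Then $|Z_t|\le6\Lambda$. Conditionally on the past,
$$\mathbb E Z_t\ge\gamma,\qquad\Pr[Z_t\ne A_t]\le\zeta\Lambda^{13}/\epsilon.$$

*Proof.* Given the past, $x$ has the marginal distribution conditioned on $B$. By (2),
$$\Pr[B]\ge r\Lambda^{-10}\ge\epsilon\Lambda^{-13}.\tag{5}$$
On $B$, the event $|m^*|>4\Lambda$ implies $|(z^*-\bar z)\cdot x|>3\Lambda$. By (2) and (4), this has unconditional probability at most $\zeta$. The bound on $\Pr[Z_t\neq A_t]$ follows.

If $x$ is accepted and $|m^*|\le4\Lambda$, then $1-\lambda m^*\in[\frac12,\frac32]$. So $|Z_t|\le6\Lambda$. Since $\mathbb E[ym^*\mid x]=s(x)|m^*|$, we also get
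$$\mathbb E Z_t\ge\tfrac12\,\mathbb E\big[s(x)\,|m^*|\,\mathbf 1\{x\text{ accepted},\ |m^*|\le4\Lambda\}\ \big|\ B\big].\tag{6}$$
We now exhibit an event on which the integrand is large.

*The variance is often large.* Write $\Sigma=\sum_{i=1}^d\nu_if_if_i^\top$ in an orthonormal eigenbasis. For each $i$ with $\Pi f_i\ne0$, let
$$E_i=\{|f_i\cdot x|\ge|\Pi f_i|/(2K)\}.$$
Use the coordinates $u\cdot x$ and $(\Pi f_i/|\Pi f_i|)\cdot x$. For each value of the first, $E_i$ fails only when the second lies in an interval of length $1/K$. This leaves a subset of $[-1/K,1/K]$ of length at least $1/K$. Thus $\Pr[E_i\cap B]\ge2b/K^2$, and by (1) and (2),
$$\Pr[E_i\mid B]\ge\frac2{5K^3\Lambda}\ge8\Lambda^{-2}.$$
The variable
$$Y=\frac{\sum_i\nu_i|\Pi f_i|^2\,\mathbf 1_{E_i}}{\operatorname{tr}(\Pi\Sigma)}$$
lies in $[0,1]$ and has $\mathbb E[Y\mid B]\ge8\Lambda^{-2}$. So $\Pr[Y\ge4\Lambda^{-2}\mid B]\ge4\Lambda^{-2}$. On that event, since this is not a collapse round,
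$$m_2\ge x^\top\Sigma x\ge\frac{\operatorname{tr}(\Pi\Sigma)\,Y}{4K^2}\ge\Lambda^{-7}.$$

*Three bad events are rare.* Each of the following has unconditional probability at most $r\Lambda^{-12}$. By (5), each therefore has probability at most $\Lambda^{-2}$ given $B$.

1. $s(x)<\sigma$. This uses the hypothesis of the theorem and $r>\epsilon\Lambda^{-3}$.
2. $|m^*|\le\Lambda^{-14}$. This uses (2) for the band $|w^*\cdot x|\le r\Lambda^{-14}$.
3. Either $|f_i\cdot x|>\Lambda$ for some $i$, or $|(z^*-\bar z)\cdot x|>3\Lambda$. This has probability at most $(d+1)\zeta$.

On $B$ and outside the third event, (4) gives $|x|^2\le d\Lambda^2$, $m_2\le4\Lambda^2$ and $|m^*|\le4\Lambda$.

Hence, with probability at least $\Lambda^{-2}$ given $B$, the example is accepted, $s(x)\ge\sigma$, and $\Lambda^{-14}\le|m^*|\le4\Lambda$. By (6), $\mathbb EZ_t\ge\frac12\sigma\Lambda^{-16}\ge\gamma$. $\square$

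**Lemma 8.** With probability at least $1-3T\zeta\Lambda^{13}/\epsilon$, the output of the phase is within $r/2$ of $w^*$.

*Proof.* Let $\mathcal Q$ and $\mathcal C$ be the sets of query rounds and collapse rounds. Consider the martingale whose increment is $Z_t-\mathbb E[Z_t\mid\text{past}]$ in query rounds and zero otherwise. Its increments are bounded by $12\Lambda$. By Azuma's inequality, it ends below $-\gamma T/4$ with probability at most $\exp(-\gamma^2T/(4608\Lambda^2))\le\zeta$. So Lemma 7 gives
$$\sum_{t\in\mathcal Q}A_t\ge\gamma|\mathcal Q|-\gamma T/4,\tag{7}$$
except with probability $\zeta+T\zeta\Lambda^{13}/\epsilon$.

Boundary rounds have $A_t\ge\frac12\ge\gamma$. Combining (7) with Lemma 6 gives
$$\gamma(T-|\mathcal C|)+\sum_{t\in\mathcal C}A_t\le\gamma T/2,$$
that is, $\sum_{t\in\mathcal C}(A_t-\gamma)\le-\gamma T/2<0$. Thus $\mathcal C$ is nonempty, and Lemma 5(b) yields
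$$\frac1{|\mathcal C|}\sum_{t\in\mathcal C}\sin^2\angle(u_t,w^*)\le r^2(2\Lambda^{-4}+\gamma)\le3r^2\Lambda^{-4}.$$

The eigenvector $\hat u$ minimizes $\sum_{t\in\mathcal C}\sin^2\angle(u_t,\cdot)$, so it satisfies the same bound. For unit vectors, $\sin\angle(u,u')=\|uu^\top-u'u'^\top\|_F/\sqrt2$, which obeys the triangle inequality. Hence $\sin\angle(\hat u,w^*)\le2\sqrt3\,r\Lambda^{-2}$. It follows that one of $\pm\hat u$ is within $5r\Lambda^{-2}\le r/2$ of $w^*$.

Suppose it is $\hat u$; the other case is symmetric. Outside an event of probability $\zeta$, we have $|(\hat u-w^*)\cdot x|\le5/\Lambda<1/(2K)$. Regularity gives $\Pr[|\hat u\cdot x|>1/(2K)]\ge2/K^3$. So the mean of (3) is at least
$$\sigma(2/K^3-\epsilon\Lambda^{-15})-2\zeta\ge\sigma/K^3.$$
By Hoeffding's inequality, the sign test fails with probability at most $\exp(-T\sigma^2/(2K^6))\le\zeta$. $\square$

*Proof of Theorem 1.* There are at most $\Lambda$ phases. Initially $|w^*-c|=1=r$, and Lemma 8 maintains $|w^*-c|\le r$.

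Abort if any query round needs more than $\lceil\Lambda^{14}/\epsilon\rceil$ draws. By (5), this has probability at most $e^{-\Lambda}\le\zeta$ per round. Since $T\le2d\Lambda^{39}/\sigma^2$, condition (1) bounds the total failure probability by $4T\zeta\Lambda^{14}/\epsilon\le\delta$.

On success, the final $c$ satisfies $|c-w^*|\le\epsilon\Lambda^{-3}$. Disagreement at $x$ requires $|w^*\cdot x|\le\epsilon\Lambda^{-2}$ or $|(c-w^*)\cdot x|>\epsilon\Lambda^{-2}$. By (2), it has probability at most $5K\epsilon/\Lambda+\zeta\le\epsilon$.

The algorithm uses at most $2T\Lambda$ labels and $T\Lambda(\lceil\Lambda^{14}/\epsilon\rceil+1)$ examples, which are within the stated bounds. Each example costs $O(d)$ arithmetic operations. Each round costs one symmetric matrix exponential and $O(d^3)$ further operations. $\square$

We have assumed exact arithmetic. Only Lemma 6 uses the exponential form of $P_t$, and it has enough slack for $P_t$ to be any positive semidefinite trace-one approximation of sufficient inverse-polynomial accuracy.

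## 5. Proof of Theorem 2

Write the standard Gaussian example as $x=(t,z)\in\mathbb R\times\mathbb R^{d-1}$, and let $\Phi$ be the normal distribution function. For $\theta\in(0,1]$ and a unit vector $v\in\mathbb R^{d-1}$, put
$$h_v(x)=\operatorname{sign}(t+\theta\,v\cdot z),\qquad s_0(t)=a\,(2\Phi(|t|)-1)^q\le a|t|^q.$$
The variable $2\Phi(|t|)-1$ is uniform on $[0,1]$. So every $s\ge s_0$ satisfies (T).

Take $s=s_0$ and $\theta=9\epsilon$. Let $v$ be uniform on a set $\mathcal V$ of $e^{\Omega(d)}$ unit vectors with pairwise distances at least $1$. Gaussian disagreement equals the angle divided by $\pi$. Distinct $h_v$ therefore disagree with probability at least $\theta/(\pi\sqrt2)>2\epsilon$, so a successful learner identifies $v$.

Modify each instance by setting $\mathbb E[y\mid x]=s_0(t)\operatorname{sign}(t)$ whenever $|t|>\bar\epsilon$. This changes the label distribution only if $|v\cdot z|\ge\sqrt{2\log(24N)}$, which has probability at most $1/(12N)$. The learner therefore still identifies $v$ with probability at least $7/12$.

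Compare the modified instance with a reference instance that agrees with it for $|t|>\bar\epsilon$ and has fair labels for $|t|\le\bar\epsilon$. The reference does not depend on $v$. Given $x$, the KL divergence of the modified label distribution from the reference is at most
$$a^2\bar\epsilon^{2q}\,\mathbf 1\{|t|\le\bar\epsilon\}.$$

By the chain rule, the divergence between the learner's transcripts is at most $na^2\bar\epsilon^{2q}$. By data processing from the fully labeled sample, it is also at most $Na^2\bar\epsilon^{1+2q}$. Fano's inequality gives
$$\tfrac7{12}\log|\mathcal V|-\log2\le a^2\bar\epsilon^{2q}\min\{n,N\bar\epsilon\}.$$
The left side is $\Omega(d)$ for large $d$. $\square$

## 6. Proof of Theorem 3

We add a strong signal to the instances of Section 5. It makes mistakes costly, but its low-degree moments do not depend on $v$. Moment matching for SQ lower bounds is due to [14]. It was applied in [15] to noise rates that may equal $1/2$ on large sets, a case that (T) excludes.

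Throughout, $v$ is uniform on the unit sphere of $\mathbb R^D$, where $D=d-1$. Let $H_j$ be the orthonormal Hermite polynomials. They satisfy
$$\mathbb E_z[H_i(v\cdot z)H_j(v'\cdot z)]=\mathbf 1\{i=j\}\,(v\cdot v')^j.\tag{8}$$

**Lemma 9.** Let $j\ge1$ and let $\ell\ge2$ be even.

(a) Suppose that a measurable family $\psi_v$ in a real Hilbert space satisfies $|\langle\psi_v,\psi_{v'}\rangle|\le|v\cdot v'|^j$. Then for every $\varphi$,
$$\big\|\langle\varphi,\psi_v\rangle\big\|_{L^\ell(v)}\le\|\varphi\|\,(j\ell/D)^{j/4}.$$

(b) For $p\in(1,2]$ and bounded $\varphi:\mathbb R^D\to\mathbb R$,
$$\big\|\mathbb E_z[\varphi(z)H_j(v\cdot z)]\big\|_{L^\ell(v)}\le C_{j,\ell,p}\,D^{-1/2}\,\|\varphi\|_p.$$

*Proof.* For even $i$ and a unit vector $e$, we have $\mathbb E(v\cdot e)^i\le(i/D)^{i/2}$.

(a) We use the tensor-power argument, as in [16]. By Cauchy–Schwarz, with $v'$ an independent copy of $v$,
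$$\mathbb E\langle\varphi,\psi_v\rangle^\ell=\langle\varphi^{\otimes\ell},\mathbb E\psi_v^{\otimes\ell}\rangle\le\|\varphi\|^\ell\big(\mathbb E\langle\psi_v,\psi_{v'}\rangle^\ell\big)^{1/2}\le\|\varphi\|^\ell(j\ell/D)^{j\ell/4}.$$

(b) On the left we may replace $\varphi$ by its degree-$j$ Hermite component $\varphi_j$. Let $p'=p/(p-1)$. Gaussian hypercontractivity [17] states that $\|\varphi_j\|_{p'}\le(p'-1)^{j/2}\|\varphi_j\|_2$. Hölder's inequality gives $\|\varphi_j\|_2^2\le\|\varphi\|_p\|\varphi_j\|_{p'}$. Together these give
$$\|\varphi_j\|_2\le(p'-1)^{j/2}\|\varphi\|_p.$$
For $j\ge2$, apply (a) and (8). For $j=1$, the expression is linear in $v$, with a coefficient vector of norm $\|\varphi_1\|_2$. Its $L^\ell$ norm is at most $\|\varphi_1\|_2\sqrt{\ell/D}$. $\square$

### The instances

Let $k=\lceil4\tau\rceil$. For $L>1$, define
$$\phi(g)=-\tfrac14\mathbf 1\{g<-L-1\}-\tfrac18\mathbf 1\{-L-1\le g\le-L\}+R(g)\,\mathbf 1\{|g|\le1\}.$$
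Here $R$ is the polynomial of degree at most $k$ that makes $\phi$ orthogonal to $H_0,\dots,H_k$ under the Gaussian measure.

This $R$ solves a linear system whose matrix is the Gram matrix of $H_0,\dots,H_k$ restricted to $[-1,1]$. That matrix is invertible and does not depend on $L$, while the right-hand side tends to zero as $L\to\infty$. So we can fix $L=L(k)$ with $|R|\le\frac18$ on $[-1,1]$.

Put $M=\frac18+\phi$. Then $M$ is nonnegative on $(-L,\infty)$, zero on $[-L-1,-L]$, and equal to $-\frac18$ below $-L-1$. Moreover,
$$|M|\le\tfrac14,\qquad\mathbb EM=\tfrac18,\qquad\mathbb E|M|=\tfrac18+\kappa,\qquad\text{where }\kappa=\Phi(-L-1)/4.$$

Let $\theta=21\epsilon/\kappa$, and choose $\epsilon_0$ so that $(L+1)\theta\le1$. The slab $S=\{L\theta\le t\le(L+1)\theta\}$ then has $\Pr[S]\ge\theta/5$. Instance $v$ has $\mathbb E[y\mid x]=U(t,v\cdot z)$, where
$$U(t,g)=s_0(t)\operatorname{sign}(t+\theta g)+\mathbf 1_S(t)\,M(g).$$
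On $S$, any nonzero value of $M(g)$ has the sign of $t+\theta g$. So the target is $h_v$, and $s=s_0+\mathbf 1_S|M|\le\frac34$. Condition (T) holds.

### A fixed query rarely depends on $v$

Below, $C$ denotes constants that depend only on $q,\tau,\iota$. Let $\sigma=a\epsilon^q$. Expand
$$U(t,g)=\sum_{j\ge0}\beta_j(t)H_j(g),\qquad\sum_j\beta_j(t)^2\le1.$$
For $1\le j\le k$, both $M$ and the constants are orthogonal to $H_j$. Therefore
$$|\beta_j(t)|=s_0(t)\,\big|\mathbb E_g[(\operatorname{sign}(t+\theta g)-\operatorname{sign}t)H_j(g)]\big|\le2a|t|^qe^{-t^2/(4\theta^2)},$$
by Cauchy–Schwarz. It follows that
$$\|\beta_j\|_\infty\le C\sigma,\qquad\|\beta_j\|_1\le C\sigma\epsilon\qquad(1\le j\le k).\tag{9}$$

For a query $f$, call $\mathbb E[f(x)\beta_0(t)]$ the *default answer*. It does not depend on $v$. Its error on instance $v$ is
$$F(v)=\mathbb E\big[f(x)\,(U(t,v\cdot z)-\beta_0(t))\big].$$
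We claim that
$$\Pr_v\big[|F(v)|>\operatorname{tol}(f)\big]\le Cd^{-\tau-1}.\tag{10}$$

If $\|f\|_1<1/(4N)$, then $|F|\le2\|f\|_1\le\operatorname{tol}(f)$ for every $v$. So assume $\|f\|_1\ge1/(4N)$. Then
$$\operatorname{tol}(f)\ge d^{-\tau}/2,\qquad\omega:=\min\{\|f\|_1,\epsilon\}\ge d^{-\tau}/4.$$
Fix an even $\ell\ge4(\tau+1)/\iota$. Split $F=F_1+\dots+F_k+F_{>k}$ by Hermite degree.

*High degrees.* By (8), Lemma 9(a) applies to $\psi_v=\sum_{j>k}\beta_j(t)H_j(v\cdot z)$ with exponent $k+1$. Thus
$$\|F_{>k}\|_{L^\ell(v)}\le Cd^{-(k+1)/4}\le Cd^{-1/4}\operatorname{tol}(f).$$

*Low degrees.* For $1\le j\le k$, let $\varphi(z)=\mathbb E_t[f(t,z)\beta_j(t)]$, so that $F_j(v)=\mathbb E_z[\varphi(z)H_j(v\cdot z)]$. By (9), $\|\varphi\|_\infty\le C\sigma$ and $\|\varphi\|_1\le C\sigma\omega$. Choose $p$ with $1-1/p=\iota/(4\tau)$. Then
$$\|\varphi\|_p\le C\sigma\omega^{1/p}\le C\sigma\omega\,d^{\iota/4}.$$
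Lemma 9(b) gives $\|F_j\|_{L^\ell(v)}\le C\sigma\omega\,d^{-1/2+\iota/4}$.

Either hypothesis of the theorem implies $\sigma\omega\le d^{(1-\iota)/2}\operatorname{tol}(f)$. For the hypothesis on $n$, use $\omega\le\|f\|_1$. For the hypothesis on $N$, use $\omega\le\sqrt{\epsilon\|f\|_1}$.

Altogether, $\|F\|_{L^\ell(v)}\le Cd^{-\iota/4}\operatorname{tol}(f)$. Markov's inequality applied to $F^\ell$ proves (10).

### A fixed classifier has large excess error

Fix any $h:\mathbb R^d\to\{\pm1\}$. On $S$ we have $|M(v\cdot z)|\,h_v=M(v\cdot z)$. So on instance $v$,
$$\operatorname{exc}(h)\ge\tfrac12\mathbb E\big[\mathbf 1_S\,(|M|-hM)\big]\ge\tfrac12\Big(\kappa\Pr[S]-\mathbb E[\mathbf 1_S\,h\,\phi(v\cdot z)]\Big).$$
The function $\phi$ has mean zero and $|\phi|\le1$. By (8), Lemma 9(a) applies with $j=1$, $\ell=2$, $\varphi=\mathbf 1_Sh$ and $\psi_v=\mathbf 1_S\,\phi(v\cdot z)/\sqrt{\Pr[S]}$. It shows that the last expectation has $L^2(v)$ norm at most $\Pr[S](2/D)^{1/4}$. Hence, with probability at least $1-Cd^{-1/2}$ over $v$,
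$$\operatorname{exc}(h)\ge\kappa\Pr[S]/4\ge\kappa\theta/20>\epsilon.\tag{11}$$

### Conclusion

Let the oracle give the default answer whenever it is valid, and the exact answer otherwise. Fix the algorithm's random seed and consider its run on default answers. The queries and output of that run do not depend on $v$.

By (10) and a union bound, this is the actual run with probability at least $1-C/d$ over $v$. By (11), its output has excess error above $\epsilon$ with probability at least $1-Cd^{-1/2}$. Averaging over the seed shows that, for large $d$, some $v$ makes the algorithm fail with probability at least $2/3$. $\square$

## 7. Proof of Corollary 4

*Lower bounds.* Suppose that $n\le d^{C}\epsilon^{-2q+\rho}$ for some $C,\rho>0$. Take $\epsilon=d^{-C/\rho}$, so that $n\le\epsilon^{-2q}$. This contradicts Theorem 3 for a large enough fixed $\tau$ and large $d$. The same argument applies to $N$.

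*Upper bounds.* Run the algorithm of Section 3 with the oracle $\mathrm{SQ}(n,N)$, where
$$n=(32(d+1)V/\gamma)^2=\tilde O(d^4\epsilon^{-2q}),\qquad N=n\Lambda^{13}/\epsilon.$$
In a query round, $G_t$ has the form $y\,\Gamma(x)$ with $\|\Gamma(x)\|\le V$. Query each entry of $\Gamma\mathbf 1_B/V$. By (5), the answers yield a symmetric matrix within $\gamma/32$ of $\mathbb E[y\Gamma(x)\mid B]$ in operator norm. Use this matrix as $G_t$.

The maps $G\mapsto\|G\|$ and $G\mapsto\langle G^2,P\rangle^{1/2}$ are seminorms. So Lemma 5 still gives $\|G_t\|\le V$ and $\langle G_t^2,P_t\rangle\le V$, which is all that Lemma 6 needs.

By Lemma 7, every query round now has
$$A_t\ge\gamma-2V\zeta\Lambda^{13}/\epsilon-\gamma/8\ge3\gamma/4.$$
Thus (7) holds deterministically. The sign test becomes a single query, with error at most $n^{-1/2}<\sigma/K^3$. The rest of the proof of Theorem 1 is unchanged, and the number of calls is $O(d^2T\Lambda)$. $\square$

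## References

1. A. Saha, T. Koren, Y. Mansour. Dueling convex optimization with general preferences. arXiv, October 2022.
2. A. B. Tsybakov. Optimal aggregation of classifiers in statistical learning. *Ann. Statist.*, 2004.
3. P. Massart, É. Nédélec. Risk bounds for statistical learning. *Ann. Statist.*, 2006.
4. S. Hanneke, H. Wang, M. Xu. Optimal learning under Tsybakov noise. arXiv:2608.08416.
5. M.-F. Balcan, A. Broder, T. Zhang. Margin based active learning. COLT 2007. M.-F. Balcan, P. Long. Active and passive learning of linear separators under log-concave distributions. COLT 2013.
6. I. Diakonikolas, D. Kane, V. Kontonis, C. Tzamos, N. Zarifis. A polynomial time algorithm for learning halfspaces with Tsybakov noise. arXiv:2010.01705.
7. C. Zhang, Y. Li. Improved algorithms for efficient active learning halfspaces with Massart and Tsybakov noise. COLT 2021; arXiv:2102.05312.
8. Y. Li, C. Zhang. Efficient active learning halfspaces with Tsybakov noise: a non-convex optimization approach. AISTATS 2024; arXiv:2310.15411.
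9. L. Lovász, S. Vempala. The geometry of logconcave functions and sampling algorithms. *Random Structures & Algorithms*, 2007.
10. M.-F. Balcan, V. Feldman. Statistical active learning algorithms for noise tolerance and differential privacy. arXiv:1307.3102.
11. C. Zhang, J. Shen, P. Awasthi. Efficient active learning of sparse halfspaces with arbitrary bounded noise. arXiv:2002.04840.
12. K. Tsuda, G. Rätsch, M. Warmuth. Matrix exponentiated gradient updates for on-line learning and Bregman projection. *JMLR*, 2005. S. Arora, S. Kale. A combinatorial, primal-dual approach to semidefinite programs. STOC 2007.
13. E. Price, Y. Zhou. A competitive algorithm for agnostic active learning. NeurIPS 2023.
14. I. Diakonikolas, D. Kane, A. Stewart. Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. FOCS 2017.
15. I. Diakonikolas, D. Kane, V. Kontonis, C. Tzamos, N. Zarifis. Learning general halfspaces with general Massart noise under the Gaussian distribution. arXiv:2108.08767.
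16. M. Brennan, G. Bresler, S. Hopkins, J. Li, T. Schramm. Statistical query algorithms and low-degree tests are almost equivalent. COLT 2021.
17. S. Janson. *Gaussian Hilbert Spaces*, Chapter 5. Cambridge University Press, 1997.
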